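\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\PG}{PG}

\begin{document}

\sloppy

\title[Szemer\'edi's theorem for a line and a point]{Bounds in the
multidimensional Szemer\'edi theorem for a line and a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11B30, 05D10}
\keywords{Szemer\'edi's Theorem, L-shapes, corners, Gowers norms,
Erd\H os-Stone Theorem}

\begin{abstract}
Let $A$ be a subset of $\{1,\dots,N\}^2$ containing no configuration
$(x,y),(x,y+d),\dots,(x,y+(k-1)d),(x+d,y)$ with $d>0$. We prove that
$$\frac{|A|}{N^2}=O\left((\log\log\log\log\log N)^{-c}\right),$$
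where $c>0$ and the implied constant depend only on $k$. A bound of
this form follows for every integer pattern that has all but one of
its points on a line. The proof is a reduction to Szemer\'edi's
Theorem.
\end{abstract}

\maketitle

\section{Introduction}

Write $[N]=\{1,\dots,N\}$, and call a set
$$\{(x,y),(x,y+d),\dots,(x,y+(k-1)d),(x+d,y)\}\qquad(d>0)$$
an {\em L-shape of length $k$}. If $S\subseteq[N]$ has no $k$-term
arithmetic progression, then $[N]\times S$ has no L-shape of length
$k$. So any bound for L-shapes gives a bound in Szemer\'edi's Theorem.
We prove a converse, at the price of three exponentials. Let
$N_k(\beta)$ be the least positive integer $n$ such that each subset of
$[n]$ of size at least $\beta n$ contains a non-constant $k$-term
arithmetic progression.

\begin{theorem}[Main Theorem]\label{main}
For each integer $k\ge2$ there is a constant $C$ such that, if
$0<\alpha\le1$ and
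$$N\ge\exp\exp\exp\left(N_k(\alpha/8)^C\right),$$
then every $A\subseteq[N]^2$ with $|A|\ge\alpha N^2$ contains an
L-shape of length $k$.
\end{theorem}

The motivation is the problem of finding reasonable bounds in the
multidimensional Szemer\'edi Theorem; see Peluse~[\ref{pel}] for a
discussion. A {\em pattern} is a finite set $P\subseteq\bZ^D$, and a
{\em copy} of $P$ is a set $z+dP$ with $z\in\bZ^D$ and $d$ a positive
integer. Let $\ex(P;N)$ be the largest size of a subset of $[N]^D$
with no copy of $P$. Furstenberg and Katznelson~[\ref{fk}] proved that
$\ex(P;N)=o(N^D)$. A bound is considered {\em reasonable} if it saves
a power of $\log_{(j)}N$, the $j$-fold iterated logarithm, for some
fixed $j$. To our knowledge, such bounds were known only for collinear
patterns and for patterns with three points. We solve the problem for
all patterns consisting of a collinear set and one more point.

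\begin{theorem}\label{cor}
If all but at most one of the points of a pattern $P\subseteq\bZ^D$
are collinear, then there is a constant $c>0$ such that
$$\ex(P;N)=O\left(\frac{N^D}{(\log_{(5)}N)^c}\right).$$
\end{theorem}

Part of our argument resembles the inductive step in the proof of the next
theorem, which is due to Geelen and Nelson~[\ref{gn}].

\begin{theorem}[Geometric Erd\H os-Stone Theorem]\label{gnthm}
Let $H$ be a geometry over the field of order $q$ with critical
exponent $c>0$. As $n\to\infty$, the largest density of a subset of
$\PG(n-1,q)$ with no copy of $H$ tends to $1-q^{1-c}$.
\end{theorem}

To add a layer to a configuration, Geelen and Nelson fix a flat and
call a point good if each of its extensions by that flat is available.
A count shows that the good points are dense. They apply a density
theorem to the good points, and join the resulting configuration to the
fixed flat. We fix a {\em label} for the point off the line, and call
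a point good if it is compatible with that label in each of the $k$
positions on the line. A count again shows that the good points are
dense, and we apply Szemer\'edi's Theorem to them. Most of our work
goes into constructing the labels.

\section{Old results}

L-shapes of length $2$ are called {\em corners}. Ajtai and
Szemer\'edi~[\ref{as}] showed that corner-free sets have density
$o(1)$. Shkredov~[\ref{shk}] gave the first reasonable bound, and
Jaber, Liu, Lovett, Ostuni and Sawhney~[\ref{jllos}] obtained a
quasipolynomial one. Both are stronger than Theorem~\ref{main} when
$k=2$.

The closest earlier result is due to Peluse~[\ref{pel}]. She treated
L-shapes of length $3$ in $\mathbb F_p^n\times\mathbb F_p^n$, for
$p\ge11$, and saved a logarithm iterated a fixed but very large number
of times. In the integers, the only bounds that we know of for $k\ge3$
are those valid for all patterns. These come from hypergraph
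regularity~[\ref{gow2}, \ref{nrs}] or from the density Hales-Jewett
Theorem~[\ref{poly}] and are of Ackermann type; a preprint of
Shelah~[\ref{shelah}] gives a primitive recursive bound. None of them
is reasonable in the above sense.

We rely on two theorems of Gowers~[\ref{gow}]. The first is needed
only to deduce Theorem~\ref{cor}.

\begin{theorem}\label{szthm}
For each $k\ge2$ there is a constant $C$ such that
$N_k(\beta)\le\exp\exp(\beta^{-C})$ for all $0<\beta\le\frac12$.
\end{theorem}

For a real function $f$ on $\bZ/n\bZ$, the norm $\|f\|_{U^m}$ is
defined by
$$\|f\|_{U^m}^{2^m}=\bE_{x,h_1,\dots,h_m}
\prod_{\omega\in\{0,1\}^m}f(x+\omega\cdot h).$$
The second theorem is [\ref{gow}, Theorem 18.1]; we use a slight
weakening of the form given by Sanders~[\ref{san}, Section 2.2].

\begin{theorem}\label{invthm}
For each $m\ge2$ there is a constant $C$ with the following property.
If $n$ is prime, $0<\epsilon\le\frac12$, and
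$f:\bZ/n\bZ\to[-1,1]$ satisfies $\|f\|_{U^m}\ge\epsilon$, then $[n]$
has a partition into at most $\epsilon^{-C}n^{1-\epsilon^C}$
arithmetic progressions $Q$ such that
$\sum_Q\left|\sum_{s\in Q}f(s)\right|\ge\epsilon^Cn$.
\end{theorem}

Several other ideas below are borrowed. The labels are built by an
energy increment, as in the weak regularity lemma of Frieze and
Kannan~[\ref{frk}]. Our reducible functions are relatives of Tao's
uniformly almost periodic functions~[\ref{tao1}]. Lemma~\ref{meta}
adapts the norm convergence arguments of Tao~[\ref{tao2}] and
Walsh~[\ref{walsh}], and Lemma~\ref{varn} is the averaging argument of
Varnavides~[\ref{var}]. The count of good points is a crude form of
an inequality of Chu~[\ref{chu}]. Mandache~[\ref{man}] used labels and
an inequality of this kind to count corners.

\section{New results}

Fix $k\ge2$. From now on, implied constants depend only on $k$, as
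does $C$, whose value may change from one occurrence to the next.
For $0\le\lambda<k$ let
$$c_\lambda=(-1,\lambda)\qquad\text{and}\qquad
\ell_\lambda(x,y)=y+\lambda x,$$
so that $\ell_\lambda(c_\lambda)=0$. It is convenient to describe an
L-shape from the point that is off the line.

\begin{theorem}[Reformulation of Theorem~\ref{main}]\label{main2}
Let $0<\alpha\le1$ and $N\ge\exp\exp\exp(N_k(\alpha/8)^C)$. If
$A\subseteq[N]^2$ and $|A|\ge\alpha N^2$, then there are $p\in A$ and
$d>0$ such that $p+dc_\lambda\in A$ for all $0\le\lambda<k$.
\end{theorem}

The proof needs some terminology and five lemmas.

A {\em grid} of {\em size} $M$ and {\em step} $r$ is a translate $B$
of $\{0,r,\dots,(M-1)r\}^2$; its {\em width} is $(M-1)r$. Single
points are grids of size $1$. We set
$$\rho(B)=M^{-1/4},\qquad H=\lceil\sqrt M\,\rceil,\qquad
I(B)=\{0,r,\dots,(H-1)r\},$$
and let $J(B)$ be the set of multiples of $r$ whose absolute value is
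at most $k$ times the width. The average of a function bounded by $1$
changes by $O(\rho(B))$ when
\begin{itemize}
\item[(a)] its range $B$ is translated by $dv$, where $d\in I(B)$ and
$v\in\bZ^2$ has length $O(1)$; or
\item[(b)] its range $I(B)$ is translated by a multiple of $r$ of
absolute value $O(rM^{1/4})$.
\end{itemize}
A grid $B'\subseteq B$ is {\em deep} in $B$ if it is a single point,
or if its step is divisible by $k!\,r$ and its width is at most
$rM^{1/4}$. In that case the elements of $I(B')$ and $J(B')$ are
multiples of $k!\,r$ of absolute value $O(rM^{1/4})$, and every
subgrid of $B'$ is also deep in $B$.

A {\em tiling} is a partition into grids. A refinement of a partition
has {\em cost} $\Gamma\ge1$ if it divides each part $B$ into at most
$\Gamma|B|^{1-1/\Gamma}$ parts. By H\"older's inequality, costs
multiply under successive refinements. A refinement of a tiling is
{\em deep} if each new grid is deep in the old grid containing it.
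Every tiling has a deep refinement of cost $O(1)$: cut each grid into
grids of step $k!\,r$ and size $\max(1,\lfloor M^{1/4}/k!\rfloor)$,
and make the $O(M^{5/4})$ leftover points into grids of size $1$.

When $\cB$ is a tiling of $[N]^2$, we let $p$ be a uniformly random
point of $[N]^2$, let $B(p)$ be its grid, and set
$\rho(\cB)=\bE\,\rho(B(p))$. This quantity does not decrease under
refinement. If $\cB$ has cost $\Gamma$ as a refinement of
$\{[N]^2\}$, then Jensen's inequality gives
\begin{equation}\label{mesh}
\rho(\cB)\le\left(|\cB|/N^2\right)^{1/8}
\le\left(\Gamma N^{-2/\Gamma}\right)^{1/8}.
\end{equation}

For a finite set $J\subseteq\bZ$, let $\cC_m(J)$ be the convex hull of
the products $b_1\cdots b_m$, where $b_i:J^m\to[-1,1]$ does not depend
on the $i$th coordinate. This class is closed under multiplication.
Moreover, a function on $J^{2k}$ lies in $\cC_{2k}(J)$ if it lies in
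$\cC_k(J)$ for each choice of its first $k$ coordinates; to see this,
sample a product independently for each such choice.

A function $u:\bZ\to[-1,1]$ is {\em $(m,J,\tau)$-reducible} if, for
each $s\in\bZ$, the function
$$(n_1,\dots,n_m)\mapsto u(s+n_1+\dots+n_m)$$
on $J^m$ is uniformly within $\tau$ of a member of $\cC_m(J)$. This
property survives translating $u$, taking convex combinations, and
shrinking $J$. It survives taking products if we add the errors
$\tau$. Also, $(k,J,\tau)$-reducible functions are
$(2k,J,\tau)$-reducible.

The first lemma shows that reducible functions are locally almost
constant. It is our only use of Theorem~\ref{invthm}.

\begin{lemma}\label{flat}
Let $B$ be a grid, let $0\le\lambda<k$ and $0<\eta\le\frac12$, and let
$u$ be $(2k,J(B),\tau)$-reducible. Then $B$ has a tiling of cost
$\exp(\eta^{-C})$, and there is a function $v:B\to[-1,1]$ that is
constant on each of its grids, such that
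$$\bE_{p\in B}\left(u(\ell_\lambda(p))-v(p)\right)^2=O(\eta+\tau).$$
\end{lemma}

\begin{proof}
Let $m=2k$. We may assume that $B$ has step $1$; let $M$ be its size.
The set $\ell_\lambda(B)$ lies in an interval $P$ with $|P|\le kM$ and
$P-P\subseteq J(B)$. We first partition $P$.

Let $Q\subseteq P$ be a progression on which $u$ has mean $\bar u$ and
variance $V\ge\max(\eta,4(m+1)\tau)$. Rescale so that $Q=[n]$, and let
$f=\frac12(u-\bar u)1_Q$. For each $x\in\{0,\dots,n-1\}^m$ we have
$$\sum_{s\in\bZ}(fu)(s+x_1+\dots+x_m)=\tfrac12nV,$$
and only terms with $-mn<s\le n$ contribute. So, for some such $s$,
the average over $x$ of the summand is at least $V/(2(m+1))$. By
reducibility there are functions $b_i$, as in the definition of
$\cC_m$, with
$$\bE_x\,f(s+x_1+\dots+x_m)\,b_1(x)\cdots b_m(x)\ge\frac{V}{4(m+1)}.$$
Choose a prime $n'$ between $2(m+1)n$ and $4(m+1)n$, and regard $f$ as
a function on $\bZ/n'\bZ$. Extend each $b_i$ to $(\bZ/n'\bZ)^m$ by
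making it zero when some coordinate other than the $i$th is out of
range. Then $m$ applications of the Cauchy-Schwarz inequality give
$\|f\|_{U^m}=\Omega(\eta)$. Apply Theorem~\ref{invthm} and intersect
the resulting progressions with $Q$. This gives a partition of $Q$
into progressions, of cost $\eta^{-C}$, that increases the mean square
of the local mean of $u$ on $Q$ by at least $\eta^C$.

Starting from $\{P\}$, refine all such parts $Q$ for as long as they
cover at least $\eta|P|$ elements. This stops after at most
$\eta^{-C}$ rounds. We obtain a partition of $P$ into progressions, of
cost $\Gamma=\exp(\eta^{-C})$, on which the average variance of $u$ is
$O(\eta+\tau)$. It has $R\le k\Gamma M^{1-1/\Gamma}$ parts.

Let $M_1=\lceil M^{1/(3\Gamma)}\rceil$. Each part $Q$ with $|Q|>M_1^2$
has common difference $r_Q\le kM/M_1^2$. For each such part, tile
$\bZ^2$ by grids of step $r_Q$ and size $M_1$, and keep those that lie
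in $B\cap\ell_\lambda^{-1}(Q)$. Suppose that $p\in B$ is not covered.
Then either $\ell_\lambda(p)$ is in a part with at most $M_1^2$ terms,
or it is among the first or last $kM_1$ terms of its part, or $p$ is
within $kM/M_1$ of the boundary of $B$. Each value of $\ell_\lambda$
is taken at most $M$ times on $B$, so the number of uncovered points
is
$$O(MRM_1^2+M^2/M_1)=O(\Gamma M^{2-1/(3\Gamma)}).$$
Make these points into grids of size $1$. The resulting tiling has
cost $O(\Gamma)$. Let $v(p)$ be the mean of $u$ on the part containing
$\ell_\lambda(p)$. Then $v$ is constant on each grid, and its mean
square error is at most $k$ times the average variance above.
\end{proof}

For a grid $B$ and functions $f_*,f_0,\dots,f_{k-1}$ on $\bZ^2$, let
$$\Lambda_B(f_*;f_0,\dots,f_{k-1})=
\bE_{p\in B}\,\bE_{d\in I(B)}\,f_*(p)\prod_{\mu=0}^{k-1}f_\mu(p+dc_\mu).$$
The {\em columns} of a function $g$ on $\bZ^2$ are the functions
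$g(x,\cdot)$. The next lemma is the source of the labels.

\begin{lemma}\label{cs}
Let $B$ be a grid with a deep tiling, let $0\le\lambda<k$, and let
$f_*,f_0,\dots,f_{k-1}:\bZ^2\to[-1,1]$. To each grid $B'$ of the
tiling one can assign a function $w:\bZ\to\{\pm1\}$, and a function
$g:\bZ^2\to[-1,1]$ with $(k,J(B'),O(\rho(B)))$-reducible columns, so
that
$$\bE_{p\in B}\,f_\lambda(p)g(p)w(\ell_\lambda(p))
\ge\tfrac12\Lambda_B(f_*;f_0,\dots,f_{k-1})^2-O(\rho(B)).$$
Here $g$ and $w$ are the functions assigned to the grid containing
$p$.
\end{lemma}

\begin{proof}
If $B$ has step $r$, then we take $g=0$ outside the translate of
$r\bZ^2$ containing $B$; so we may assume that $r=1$. Let $I=I(B)$.
By the Cauchy-Schwarz inequality,
$$\Lambda_B^2\le\bE_{p\in B}\,\bE_{d,d'\in I}
\prod_\mu f_\mu(p+dc_\mu)f_\mu(p+d'c_\mu).$$
Write $d'=d+h$ and, using (a), replace $p$ by $p-dc_\lambda$. Since
$c_\mu-c_\lambda=(0,\mu-\lambda)$, we get
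\begin{equation}\label{double}
\Lambda_B^2\le\bE_{p\in B}\,\frac1H\sum_{|h|<H}
f_\lambda(p)f_\lambda(p+hc_\lambda)g_h(p)+O(\rho(B)),
\end{equation}
where $b_{\mu,h}(q)=f_\mu(q)f_\mu(q+hc_\mu)$ and, for any $h\in\bZ$,
$$g_h(x,y)=\frac1H\sum_{d\in I\cap(I-h)}\ \prod_{\mu\ne\lambda}
b_{\mu,h}(x,y+(\mu-\lambda)d).$$

Let $B'$ be a grid of the tiling and let $n_1,\dots,n_k\in J(B')$. In
the expression for $g_h(x,y+n_1+\dots+n_k)$, replace $d$ by
$d-\sum_{\mu\ne\lambda}n_{\mu+1}/(\mu-\lambda)$ in the summand. Since
$B'$ is deep, this is an integer shift, and it changes the value by
$O(\rho(B))$. Afterwards the factor indexed by $\mu$ does not depend
on $n_{\mu+1}$. So the columns of $g_h$ are
$(k,J(B'),O(\rho(B)))$-reducible.

Now fix a point $(x_0,y_0)\in B'$. For $p=(x,y)\in B'$, replace $h$ by
$h+x-x_0$ in the summand of \eqref{double}; again the error is
$O(\rho(B))$. The summand becomes
$$f_\lambda(p)\,f_\lambda(x_0-h,\ \ell_\lambda(p)-\lambda x_0+\lambda h)\,
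g_{h+x-x_0}(x,y).$$
Among the fewer than $2H$ values of $h$, choose one for which the
average of this over $B'$ has the largest absolute value, and let
$g(x,y)=g_{h+x-x_0}(x,y)$. The middle factor is a function of
$\ell_\lambda(p)$. By linearity, we can replace it with a function $w$
taking values $\pm1$ so that the average is at least that absolute
value. The lemma follows by averaging over $B'$.
\end{proof}

We also need to compare averages taken at different scales.

\begin{lemma}\label{meta}
Let $0<\eta\le\frac12$, and let $\cB_0,\dots,\cB_T$ be tilings of
$[N]^2$, each a deep refinement of the one before. Let $B_j$ be the
grid of $\cB_j$ containing $p$. Let $f_0,\dots,f_{k-1}:\bZ^2\to[-1,1]$
be functions that may depend on $B_0$ and on a random variable
$\omega$ independent of $p$, and let
$$X_j=\bE_{d\in I(B_j)}\prod_{\lambda}f_\lambda(p+dc_\lambda).$$
If $T\ge\eta^{-C}$ and $\rho(\cB_T)\le\eta^C$, then
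$\bE|X_j-X_{j+1}|\le\eta$ for some $j<T$.
\end{lemma}

\begin{proof}
We use induction on the number of factors in the product; with no
factors, $X_j=1$. Suppose that the factors are $f_0,\dots,f_e$, and
let $\kappa=\eta/8$. Write $X_j(u)$ for the average obtained by
replacing $f_e$ with $u$.

We construct functions $\sigma_1,\sigma_2,\dots$ so that, after $m$
steps, the function $u=f_e-\kappa(\sigma_1+\dots+\sigma_m)$ satisfies
$\bE\,u(p)^2\le1-m\kappa^2$. Thus $m\le\kappa^{-2}$ and
$|u|\le2/\kappa$. Each $\sigma_i$ will have the form
\begin{equation}\label{dual}
\sigma(q)=\bE_{d\in I(B)}\,b(q-dc_e)
\prod_{\lambda<e}f_\lambda(q+d(c_\lambda-c_e)),
\end{equation}
where $B$ is one of the grids $B_j$, and $b:\bZ^2\to[-1,1]$ depends
only on $B$ and $\omega$. Let $j_0$ be the least index greater than
all of the indices $j$ used so far; initially $j_0=0$.

Let $\sigma$ be one of the $\sigma_i$, let $j\ge j_0$, and let
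$d'\in I(B_j)$. By (b), we may replace $d$ by $d+d'$ in the expression
for $\sigma(p+d'c_e)$. This gives
$$X_j(\sigma)=\bE_{d\in I(B)}\,b(p-dc_e)\,
\bE_{d'\in I(B_j)}\prod_{\lambda<e}f'_\lambda(p+d'c_\lambda)
+O(\rho(B)),$$
where $f'_\lambda(q)=f_\lambda(q)f_\lambda(q+d(c_\lambda-c_e))$. The
inner average has one factor fewer than $X_j$. Adjoin to $\omega$ a
random index $i\in[m]$, and a random element of $[0,1)$ with which to
select $d\in I(B)$. Apply the inductive hypothesis to the functions
$f'_\lambda$ and the tilings $\cB_{j_0},\cB_{j_0+1},\dots$, with
$\kappa^2$ in place of $\eta$. We obtain $j$ with
$j_0\le j\le j_0+\kappa^{-C}$ such that
$$\bE|X_j(f_e-u)-X_{j+1}(f_e-u)|
\le\kappa m\left(\kappa^2+O(\rho(\cB_T))\right)\le2\kappa.$$
(If $m=0$, take $j=0$.) If $\bE|X_j(u)|$ and $\bE|X_{j+1}(u)|$ are
both at most $3\kappa$, then we are done.

Otherwise $\bE|X_{j'}(u)|>3\kappa$ for some $j'\in\{j,j+1\}$. Let
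$B=B_{j'}$, let $b$ be the sign of $X_{j'}(u)$ on $B$ and zero
elsewhere, and define $\sigma_{m+1}$ by \eqref{dual}. By (a),
$$\bE\,u(p)\sigma_{m+1}(p)
\ge\bE|X_{j'}(u)|-O(\rho(\cB_T)/\kappa)\ge\kappa.$$
So subtracting $\kappa\sigma_{m+1}$ from $u$ decreases $\bE\,u(p)^2$
by at least $\kappa^2$, as required. The process ends before $j$
exceeds $(\kappa^{-2}+1)(\kappa^{-C}+2)$.
\end{proof}

Let $C_0$ be the implied constant in the reducibility assertion of
Lemma~\ref{cs}. A {\em $K$-labelling} of a tiling assigns to each grid
$B$ functions
$$g_i:\bZ^2\to[-1,1]\quad\text{and}\quad w_{\lambda,i}:\bZ\to\{\pm1\}
\qquad(1\le i\le K,\ 0\le\lambda<k),$$
where the columns of each $g_i$ are $(k,J(B),C_0\rho(B))$-reducible.
A refinement inherits a $K$-labelling, each grid keeping the functions
of the grid that contains it.

Let $\Theta=\{\pm1\}^K$. For a labelled grid $B$, an element
$a\in\Theta$, and a point $q\in\bZ^2$, define
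$$t_a(q)=\prod_{i=1}^K\frac{1+a_ig_i(q)}2\qquad\text{and}\qquad
\zeta_\lambda(q)=\bigl(w_{\lambda,i}(\ell_\lambda(q))\bigr)_{i=1}^K
\in\Theta.$$
The functions $t_a$ are nonnegative, they sum to $1$, and their
columns are $(k,J(B),KC_0\rho(B))$-reducible. Let $z_{\lambda,a}$ be
the indicator of $\{q:\zeta_\lambda(q)=a\}$; it is a function of
$\ell_\lambda(q)$. The {\em test averages} of $B$ are the functions
$$D_{\mathbf a}(q)=\bE_{d\in I(B)}\prod_\mu t_{a_\mu}(q+dc_\mu),$$
for $\mathbf a=(a_0,\dots,a_{k-1})\in\Theta^k$, together with the
functions
$$G_{a,\mathbf b,\lambda}(q)=\bE_{d\in I(B)}
\Bigl(t_a\prod_{\mu<\lambda}z_{\mu,b_\mu}\Bigr)(q+dc_\lambda),$$
for $a\in\Theta$, $\mathbf b\in\Theta^k$ and $0\le\lambda<k$. Let
$\Delta(B)$ be the sum of $\bE_B|X-\bE_BX|$ over all test averages
$X$, where $\bE_B$ denotes the average over $B$.

\begin{lemma}\label{stable}
Let $\cB$ be a $K$-labelled tiling of $[N]^2$ and let
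$0<\eta\le2^{-K-1}$. If every refinement $\cB'$ of $\cB$ of cost
$\exp(\eta^{-C})$ has $\rho(\cB')\le\eta^C$, then one such refinement
satisfies $\bE\,\Delta(B(p))\le\eta$.
\end{lemma}

\begin{proof}
Let $B$ be a labelled grid and let $B'$ be deep in $B$. We claim that,
on $B'$, each test average of $B$ is within $O(\rho(B))$ of an average
of products $\prod_\mu u_\mu(\ell_\mu(q))$ in which every $u_\mu$ is
$(2k,J(B'),O((K+1)\rho(B)))$-reducible.

Fix $(x_0,y_0)\in B'$. For $q=(x,y)\in B'$, we use (b) to replace $d$
by $d+x-x_0$ in the definition of the test average. The point
$q+dc_\mu$ becomes $(x_0-d,\ \ell_\mu(q)-\mu(x_0-d))$. For
$D_{\mathbf a}$ this proves the claim, since each factor is now a
translate of a column of $t_{a_\mu}$, evaluated at $\ell_\mu(q)$. For
$G_{a,\mathbf b,\lambda}$ we obtain $u(\ell_\lambda(q))$, where
$$u(s)=\bE_{d\in I(B)}\,t_a(x_0-d,\ s-\lambda(x_0-d))
\prod_{\mu<\lambda}z_\mu(s+(\mu-\lambda)(x_0-d))$$
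and $z_{\mu,b_\mu}=z_\mu\circ\ell_\mu$. Let
$n_1,\dots,n_{2k}\in J(B')$. In the expression for
$u(s+n_1+\dots+n_{2k})$, use (b) to replace $d$ by
$d+\sum_{\mu<\lambda}n_{\mu+1}/(\mu-\lambda)$. The factor $z_\mu$ then
does not depend on $n_{\mu+1}$. For fixed $d,n_1,\dots,n_k$, the
factor $t_a$ is a translate of a single column, evaluated at
$n_{k+1}+\dots+n_{2k}$. So this factor is within $KC_0\rho(B)$ of a
member of $\cC_{2k}(J(B'))$, and the claim follows.

There are $n\le\eta^{-C}$ test averages. Let $\gamma$ be a
sufficiently large fixed power of $\eta$. Starting with $\cB_0=\cB$,
we construct $\cB_{j+1}$ from $\cB_j$ as follows. First take a deep
refinement of cost $O(1)$. On each new grid $B'$, and for each test
average of the grid of $\cB_j$ containing it, consider the average of
products given by the claim. By random sampling, it is within $\gamma$
in $L^1(B')$ of the mean of $\lceil\gamma^{-2}\rceil$ of those
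products. Apply Lemma~\ref{flat}, with $\gamma^2$ in place of $\eta$,
successively to every factor of every sampled product. Let
$\cB_{j+1}$ be the resulting tiling.

The refinement from $\cB_j$ to $\cB_{j+1}$ is deep and has cost
$\exp(\eta^{-C})$. If $X_j$ denotes any one test average of the grids
of $\cB_j$, evaluated at $p$, then the $L^1$ distance from $X_j$ to a
function that is constant on the grids of $\cB_{j+1}$ is
$$O\left(\gamma+\sqrt{(K+1)\rho(\cB_j)}\right)=O(\gamma).$$

We perform this construction $\eta^{-C}$ times; the total cost still
has the form $\exp(\eta^{-C})$. Each test average is of the type
considered in Lemma~\ref{meta}, with some of the functions possibly
equal to $1$. Apply that lemma, with $\omega$ selecting a test average
at random and with $\gamma/n$ in place of $\eta$. We get an index $j$
such that $\bE|X_j-X_{j+1}|\le\gamma$ for all $n$ test averages. So
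each $X_{j+1}$ is within $O(\gamma)$ of a function that is constant on
the grids of $\cB_{j+1}$. Hence $\cB_{j+1}$ satisfies
$\bE\,\Delta(B(p))=O(n\gamma)\le\eta$.
\end{proof}

The last lemma is a counting form of Szemer\'edi's Theorem.

\begin{lemma}\label{varn}
Let $0<\beta\le\frac12$, $N_0=N_k(\beta)$, and
$\delta=\beta^k/(2N_0^3)$. For every grid $B$ and every
$t:\bZ^2\to[0,1]$,
$$\Lambda_B(1;t,\dots,t)\ge\delta\,(\bE_Bt-2\beta)-O(\rho(B)).$$
\end{lemma}

\begin{proof}
We may assume that $B$ has step $1$. We may also assume that
$H\ge4N_0$, since otherwise $\delta=O(\rho(B))$. By (a), the left side
is within $O(\rho(B))$ of
$$S=\bE_{p\in B}\,\bE_{d\in I(B)}\prod_\lambda t(p+(0,\lambda d)).$$
Let $e_0=\lfloor(H-1)/N_0\rfloor\ge H/(2N_0)$. For $p\in B$ and
$e\in[e_0]$, let $\bar t$ be the mean of $t$ on the points $p+(0,ie)$
with $i\in[N_0]$. If $\bar t\ge2\beta$, then $t\ge\beta$ on at least
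$\beta N_0$ of these points, and hence on a $k$-term progression. So
in all cases the sum of $\prod t$ over the at most $N_0^2$
non-constant $k$-term progressions among these points is at least
$\beta^k(\bar t-2\beta)$. Now average over $p$ and $e$. By (a), each
progression contributes at most $(H/e_0)S+O(\rho(B))$, and $\bar t$
has average $\bE_Bt+O(\rho(B))$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Suppose that $A$ is a counterexample, and identify $A$ with its
indicator function on $\bZ^2$. Let $\beta=\alpha/8$, let $N_0$ and
$\delta$ be as in Lemma~\ref{varn}, and set
$$\kappa=\frac{\alpha}{2k+2},\qquad
\epsilon=\tfrac14\alpha\delta\kappa^{k+1},\qquad
R=\lceil256k^5\epsilon^{-4}\rceil+1,\qquad\eta=2^{-C_1R},$$
where $C_1$ is a large constant. Since $N_0>1/\beta$, we have
$R\le N_0^C$.

We will carry out $R$ rounds of refinement, each of cost
$\exp(\eta^{-C})$. So every tiling that arises, including those in the
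hypothesis of Lemma~\ref{stable}, has cost at most $\exp\exp(N_0^C)$
as a refinement of $\{[N]^2\}$. By \eqref{mesh} and the assumption on
$N$, we may take $\rho(\cB)$ to be smaller than any fixed power of
$\eta$ for all such tilings $\cB$.

Given a $K$-labelled tiling, let $\theta\in\Theta$ be random, with
$\bP(\theta=a\mid p)=t_a(p)$. That is, given $p$, the coordinates of
$\theta$ are independent signs with means $g_i(p)$. Write
$\zeta_\lambda=\zeta_\lambda(p)$ and
$\zeta=(\zeta_0,\dots,\zeta_{k-1})$, and define
$$F_\lambda=\bP(p\in A\mid B(p),\theta,\zeta_\lambda)
\qquad\text{and}\qquad F_*=\bP(p\in A\mid B(p),\zeta).$$
The {\em energy} is $\sum_\lambda\bE F_\lambda^2$. It lies in $[0,k]$,
and it does not decrease when we refine the tiling or add labels. We
start with the tiling $\{[N]^2\}$ and $K=0$. Each round will increase
$K$ by one and the energy by at least $\epsilon^4/(256k^4)$, which
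after $R$ rounds is a contradiction.

Begin a round by applying Lemma~\ref{stable}, to get a tiling $\cB$
with $\bE\,\Delta(B(p))\le\eta$. Fix $B\in\cB$ for the moment, and
write $\Delta=\Delta(B)$ and $\rho=\rho(B)$. Conditioned on $B(p)=B$,
let $\pi$ be the joint law of $(\theta,\zeta)$, with marginals $\pi_1$
and $\pi_2$. Write $F_\lambda(a,b_\lambda)$ and $F_*(\mathbf b)$ for
the values of $F_\lambda$ and $F_*$, taking these to be zero on events
of probability zero.

We first show that $\theta$ and $\zeta$ are nearly independent. Let
$U=t_a\prod_{\mu<\lambda}z_{\mu,b_\mu}$. The function
$z=z_{\lambda,b_\lambda}$ is invariant under translation by
$c_\lambda$, so (a) gives
$$\bE_B(Uz)=\bE_B(G_{a,\mathbf b,\lambda}\,z)+O(\rho)
=(\bE_BU)(\bE_Bz)+O(\Delta+\rho).$$
Applying this for $\lambda=k-1,\dots,0$, we get
$$\pi(a,\mathbf b)=\pi_1(a)\prod_\lambda\bE_Bz_{\lambda,b_\lambda}
+O(\Delta+\rho).$$
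Summing over $a$ gives a similar estimate for $\pi_2$, and therefore
\begin{equation}\label{indep}
\sum_{a,\mathbf b}|\pi(a,\mathbf b)-\pi_1(a)\pi_2(\mathbf b)|
=O\left(2^{(k+1)K}(\Delta+\rho)\right).
\end{equation}

Next we count L-shapes in a model of $A$. For $q\in\bZ^2$, let
$$\phi_\lambda(q)=\sum_{a\in\Theta}t_a(q)F_\lambda(a,\zeta_\lambda(q)).$$
Thus $0\le\phi_\lambda\le1$, and
$\phi_\lambda(p)=\bE(F_\lambda\mid p)$ for $p\in B$. Since
$\zeta_\lambda(q+dc_\lambda)=\zeta_\lambda(q)$, we have
\begin{align*}
\Lambda_B(A;\phi_0,\dots,\phi_{k-1})
&=\bE_{q\in B}\,A(q)\sum_{\mathbf a\in\Theta^k}D_{\mathbf a}(q)
\prod_\lambda F_\lambda(a_\lambda,\zeta_\lambda(q))\\
&\ge\sum_{\mathbf b\in\Theta^k}\pi_2(\mathbf b)F_*(\mathbf b)
\sum_{\mathbf a\in\Theta^k}(\bE_BD_{\mathbf a})
\prod_\lambda F_\lambda(a_\lambda,b_\lambda)-\Delta.
\end{align*}
Call $a\in\Theta$ {\em good} for $\mathbf b$ if
$F_*(\mathbf b)\ge\kappa$ and $F_\lambda(a,b_\lambda)\ge\kappa$ for
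every $\lambda$. Let $S_{\mathbf b}$ be the set of good elements, and
let $t^{\mathbf b}=\sum_{a\in S_{\mathbf b}}t_a$. Then
$\bE_Bt^{\mathbf b}=\pi_1(S_{\mathbf b})$. Keep only the terms with
$\mathbf a\in S_{\mathbf b}^k$, and apply Lemma~\ref{varn} and then
\eqref{indep}. This gives
\begin{align*}
\Lambda_B(A;\phi_0,\dots,\phi_{k-1})
&\ge\kappa^{k+1}\sum_{\mathbf b}\pi_2(\mathbf b)\,
\Lambda_B(1;t^{\mathbf b},\dots,t^{\mathbf b})-\Delta\\
&\ge\kappa^{k+1}\delta
\bigl(\bP(\theta\in S_\zeta\mid B(p)=B)-2\beta\bigr)\\
&\qquad-O\left(2^{(k+1)K}(\Delta+\rho)\right).
\end{align*}

Now let $B=B(p)$ vary. If $F$ is any one of $F_*,F_0,\dots,F_{k-1}$,
then
$$\bP(p\in A\text{ and }F<\kappa)=\bE(F1_{F<\kappa})\le\kappa.$$
So $\bP(\theta\in S_\zeta)\ge\alpha-(k+1)\kappa=\alpha/2$. As $K<R$
and $C_1$ is large, it follows that
$$\bE\,\Lambda_B(A;\phi_0,\dots,\phi_{k-1})\ge\epsilon-\epsilon/4.$$
On the other hand, only $d=0$ contributes to
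$\Lambda_B(A;A,\dots,A)$, so
$$\bE\,\Lambda_B(A;A,\dots,A)\le\rho(\cB)\le\epsilon/4.$$
By telescoping, there is some $\lambda$ with
$$\bE\left|\Lambda_B(A;\phi_0,\dots,\phi_{\lambda-1},
A-\phi_\lambda,A,\dots,A)\right|\ge\frac{\epsilon}{2k}.$$

Take a deep refinement of $\cB$ of cost $O(1)$, and apply
Lemma~\ref{cs} in each grid of $\cB$. We obtain functions $g$ and $w$
for each new grid such that
$$\bE\,(A-\phi_\lambda)(p)\,g(p)\,w(\ell_\lambda(p))
\ge\frac{\epsilon^2}{8k^2}-O(\rho(\cB))\ge\frac{\epsilon^2}{16k^2}.$$
Extend the labelling by setting $g_{K+1}=g$, $w_{\lambda,K+1}=w$, and
$w_{\mu,K+1}=1$ for $\mu\ne\lambda$. Let $F'_\lambda$ be the new
version of $F_\lambda$. Given $p$, the new sign $\theta_{K+1}$ is
independent of the old ones and has mean $g(p)$. So the left side
above is equal to
$$\bE\,(A(p)-F_\lambda)\,\theta_{K+1}\,w(\ell_\lambda(p))
=\bE\,(F'_\lambda-F_\lambda)\,\theta_{K+1}\,w(\ell_\lambda(p)).$$
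Therefore
$$\bE(F'_\lambda)^2-\bE F_\lambda^2=\bE(F'_\lambda-F_\lambda)^2
\ge\frac{\epsilon^4}{256k^4}.$$
This completes the round, and hence the proof.
\end{proof}

It remains to deduce Theorem~\ref{cor}, whose statement we repeat.

\begin{corollary}
If all but at most one of the points of a pattern $P\subseteq\bZ^D$
are collinear, then there is a constant $c>0$ such that
$$\ex(P;N)=O\left(\frac{N^D}{(\log_{(5)}N)^c}\right).$$
\end{corollary}

\begin{proof}
Here constants may depend on $P$. After translating $P$, we can choose
$k\ge2$ and $u,v\in\bZ^D$ so that
$P\subseteq\{0,v,\dots,(k-1)v,u\}$. Let $A\subseteq[N]^D$ have density
$\alpha>0$ and contain no copy of $P$. Let
$N'=\lfloor c_0\alpha N\rfloor$ for a small constant $c_0>0$. If
$N'\ge1$ then, by averaging, there is some $z\in[N]^D$ for which
$$A'=\{(x,y)\in[N']^2:z+xu+yv\in A\}$$
has density at least $\alpha/2$. An L-shape of length $k$ in $A'$
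would give a copy of $P$ in $A$. So Theorems~\ref{main}
and~\ref{szthm} bound $N'$ by a five-fold exponential of
$(2/\alpha)^C$. The same is then true of $N$, with a larger $C$.
\end{proof}

Any improvement in Szemer\'edi's Theorem can be substituted into
Theorem~\ref{main}. For instance, the bound of Leng, Sah and
Sawhney~[\ref{lss}] shows that a subset of $[N]^2$ with no L-shape of
length $k$ has density $O(\exp(-(\log_{(5)}N)^c))$. When $k=3$, the
bound of Kelley and Meka~[\ref{km}] improves this to
$O(\exp(-(\log_{(4)}N)^c))$. Our method does not reach squares or
three-dimensional corners, because Lemma~\ref{cs} needs all but one of
the points of the pattern to lie in a single column.

\section*{References}

\newcounter{refs}

\begin{list}{[\arabic{refs}]}%
{\usecounter{refs}\setlength{\leftmargin}{10mm}\setlength{\itemsep}{0mm}}

\item\label{as}
M. Ajtai, E. Szemer\'edi,
Sets of lattice points that form no squares,
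Studia Sci. Math. Hungar. 9, (1974) 9-11.

\item\label{chu}
Q. Chu,
Multiple recurrence for two commuting transformations,
Ergodic Theory Dynam. Systems 31, (2011) 771-792.

\item\label{frk}
A. Frieze, R. Kannan,
Quick approximation to matrices and applications,
Combinatorica 19, (1999) 175-220.

\item\label{fk}
H. Furstenberg, Y. Katznelson,
An ergodic Szemer\'edi theorem for commuting transformations,
J. Analyse Math. 34, (1978) 275-291.

\item\label{gn}
J. Geelen, P. Nelson,
An analogue of the Erd\H os-Stone theorem for finite geometries,
Combinatorica 35, (2015) 209-214.

\item\label{gow}
W.T. Gowers,
A new proof of Szemer\'edi's theorem,
Geom. Funct. Anal. 11, (2001) 465-588.

\item\label{gow2}
W.T. Gowers,
Hypergraph regularity and the multidimensional Szemer\'edi theorem,
Ann. of Math. 166, (2007) 897-946.

\item\label{jllos}
M. Jaber, Y.P. Liu, S. Lovett, A. Ostuni, M. Sawhney,
Quasipolynomial bounds for the corners theorem,
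arXiv:2504.07006, (2025).

\item\label{km}
Z. Kelley, R. Meka,
Strong bounds for 3-progressions,
arXiv:2302.05537, (2023).

\item\label{lss}
J. Leng, A. Sah, M. Sawhney,
Improved bounds for Szemer\'edi's theorem,
arXiv:2402.17995, (2024).

\item\label{man}
M. Mandache,
A variant of the Corners theorem,
Math. Proc. Cambridge Philos. Soc. 171, (2021) 607-621.

\item\label{nrs}
B. Nagle, V. R\"odl, M. Schacht,
The counting lemma for regular $k$-uniform hypergraphs,
Random Structures Algorithms 28, (2006) 113-179.

\item\label{pel}
S. Peluse,
Subsets of $\mathbb F_p^n\times\mathbb F_p^n$ without L-shaped
configurations,
Compos. Math. 160, (2024) 176-236.

\item\label{poly}
D.H.J. Polymath,
A new proof of the density Hales-Jewett theorem,
Ann. of Math. 175, (2012) 1283-1327.

\item\label{san}
T. Sanders,
Bootstrapping partition regularity of linear systems,
Proc. Edinb. Math. Soc. 63, (2020) 630-653.

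\item\label{shelah}
S. Shelah,
Hales-Jewett numbers revisited,
arXiv:2607.14732, (2026).

\item\label{shk}
I.D. Shkredov,
On a generalization of Szemer\'edi's theorem,
Proc. London Math. Soc. 93, (2006) 723-760.

\item\label{tao1}
T. Tao,
A quantitative ergodic theory proof of Szemer\'edi's theorem,
Electron. J. Combin. 13, (2006) R99.

\item\label{tao2}
T. Tao,
Norm convergence of multiple ergodic averages for commuting
transformations,
Ergodic Theory Dynam. Systems 28, (2008) 657-688.

\item\label{var}
P. Varnavides,
On certain sets of positive density,
J. London Math. Soc. 34, (1959) 358-360.

\item\label{walsh}
M.N. Walsh,
Norm convergence of nilpotent ergodic averages,
Ann. of Math. 175, (2012) 1667-1688.

\end{list}

\end{document}
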